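\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\Fr}{Fr}

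\begin{document}

\title{Density of orbits of non-invertible primitive rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture, in every dimension and over every algebraically closed field of characteristic $0$, for all primitive dominant rational self-maps outside two classes: those whose iterated monodromy group is virtually abelian, and the post-critically finite ones for which this group is virtually pronilpotent. Nothing is assumed about the variety, the indeterminacy locus, the periodic points or the dynamical degrees. The main step is a non-density theorem for totally invariant subvarieties of arbitrary codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible variety over an algebraically closed field $K$ of characteristic $0$, and let $f\colon X\dra X$ be a dominant rational map. A point $x$ has a \emph{dense orbit} if all the points $f^m(x)$, $m\ge0$, are defined and form a Zariski dense set. The map $f$ is \emph{primitive} if no iterate of $f$ descends along a dominant rational map $X\dra B$ with $0<\dim B<\dim X$.

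We write $\deg f$ for the topological degree. Let $\Mon(f^m)$ be the monodromy group of the generically finite cover $f^m$, acting on its generic fiber, and let $\IMG(f)=\varprojlim\Mon(f^m)$. Call $f$ \emph{post-critically finite} if the field extensions defined by the $f^m$ are all unramified over one dense open subset of $X$. We say that $f$ has \emph{small monodromy} if $\IMG(f)$ is virtually abelian, or if $f$ is post-critically finite and $\IMG(f)$ is virtually pronilpotent.

\begin{theorem}\label{main}
If $f$ is primitive and does not have small monodromy, then some point of $X(K)$ has a dense orbit.
\end{theorem}

The hypothesis on the monodromy can often be read off from $f$ itself.

\begin{cor}\label{symmetric}
Let $f$ be primitive. Suppose that some $\Mon(f^m)$ has no transitive nilpotent normal subgroup; for instance, suppose that $\deg f=d\ge5$ and $\Mon(f)$ is $S_d$ or $A_d$. Then $f$ has a dense orbit. In particular, if $K=\overline\Q$, then rational points are potentially dense on $X$.
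\end{cor}

These are cases of the following conjecture of Medvedev--Scanlon \cite{MS} and Amerik--Bogomolov--Rovinsky \cite{ABR}, which extends one of Zhang \cite{Zhang}.

\begin{conjecture}\label{ZDO}
If every $f$-invariant rational function on $X$ is constant, then some point of $X(K)$ has a dense orbit.
\end{conjecture}

Amerik and Campana \cite{AC} settled the case of uncountable $K$. Over countable fields, the earlier results closest to ours are these.
\begin{itemize}
\item The conjecture holds for coordinatewise polynomial maps \cite{MS}, for abelian varieties (Ghioca--Scanlon \cite{GSc}), and for regular self-maps of semiabelian varieties (Ghioca--Satriano \cite{GSa}).
\item It holds when there is a fixed point with multiplicatively independent multipliers \cite{ABR}.
\item Xie \cite{Xie} proved it for endomorphisms of projective surfaces.
\item Arithmetic degrees give it under inequalities between the dynamical degrees \cite{JSXZ,MW,MX}. For example, Matsuzawa and Xie treat the case $\lambda_3(f)<\lambda_1(f)$ over $\overline\Q$.
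\end{itemize}

The maps in \cite{GSc,GSa} have abelian monodromy, and the Mordell--Lang theorem describes their orbit closures. Theorem~\ref{main} concerns the opposite situation, where there is no such description. It does not settle Conjecture~\ref{ZDO}; in particular, it says nothing about birational maps.

Our starting point is that $p$-adic interpolation and Hilbert irreducibility produce orbit closures $Y$ which are \emph{totally invariant} under an iterate $f^N$, in the sense that $\deg(f^N|_Y)=\deg f^N$. A selection argument of this kind appears in \cite[Proposition~3.7]{HK}. The difficulty is to show that there are few such $Y$. For hypersurfaces this is Cantat's theorem \cite{Cantat}. We prove a statement in all codimensions. Call $f$ \emph{simple} if it remains primitive on all finite equivariant covers (see Subsection~\ref{notation}).

\begin{theorem}\label{geometric}
Suppose that $f$ is simple, that $\deg f>1$, and that the Galois closure of $f$ is of general type. Then:
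\begin{enumerate}
\item no iterate of $f$ preserves a foliation of rank strictly between $0$ and $\dim X$;
\item the totally invariant proper subvarieties are not Zariski dense in $X$, once we discard those tangent to a certain invariant contact distribution $\cD$ (which need not exist, and never does in even dimension);
\item for every $l\ge1$, the map $f\times\dots\times f$ has a dense orbit in $X^l(K)$.
\end{enumerate}
\end{theorem}

Part (2) compares two estimates for the branch divisor of $f|_Y$. A Wronskian argument bounds it from above in terms of the canonical class of $Y$. Demailly's jet differentials on the Galois closure bound it from below, provided they do not vanish on $Y$. To rule out this vanishing, we use Cartan's classification to show that the Malgrange pseudogroup of $f$ is very large. That step rests on the Wronskian estimate again, applied along foliations.

Section~\ref{facts} collects notation and known results. Section~\ref{useful} contains the geometric arguments, including parts (1) and (2) of Theorem~\ref{geometric}. Section~\ref{proof} proves part (3), Theorem~\ref{main} and Corollary~\ref{symmetric}.

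\section{Properties of rational maps, foliations and jets}\label{facts}

\subsection{Notation}\label{notation}
In proving our results we may assume that $K$ is a countable subfield of $\C$. Geometric arguments take place over $\C$. We put $n=\dim X$.

Let $\pi\colon Z\dra X$ be dominant, and let $f_Z$ be a dominant self-map of $Z$ with $\pi f_Z=f^a\pi$ for some $a\ge1$. We call $(Z,f_Z)$ a \emph{cartesian extension} if $f_Z$ maps a general fiber $Z_x$ birationally onto $Z_{f^a(x)}$. Then $f_Z$ is birationally the base change of $f^a$ along $\pi$, so its Galois closure dominates that of $f^a$. A \emph{cover} is a cartesian extension with $\pi$ generically finite. For generically finite $\pi$, it is enough that $f_Z$ be injective on general fibers of $\pi$. The map $f$ is \emph{simple} if all its covers are primitive. Primitivity and simplicity pass to iterates. By spreading out and specializing, they also pass from $K$ to $\C$.

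Choose dense open sets such that $f\colon V'\to V$ is finite and \'etale. An irreducible subvariety $Y$ is \emph{totally invariant} if it meets $V'$ and $f$ induces a dominant self-map of $Y$ of degree $\deg f$. Equivalently, $f^{-1}(Y\cap V)=Y\cap V'\neq\emptyset$. If $\deg f>1$, this forces $\dim Y>0$.

A \emph{model} of a variety $Y$ is a smooth projective variety birational to $Y$. A \emph{nef class} on $Y$ is a nef $\mathbb R$-divisor class on some model, identified with its pull-backs to higher models. Nef classes can be intersected, and pulled back by dominant rational maps. We write $P_{Y'}$ for the push-forward of $P$ to a model $Y'$. The notation $P\le Q$ means that $Q-P$ is pseudo-effective, on a model carrying both classes.

A foliation $\cF$ on $Y$ induces one on each model $Y'$, with canonical class $K_{\cF,Y'}=c_1(\cF^\vee)$. A prime divisor is \emph{$\cF$-invariant} if $\cF$ is tangent to it at its general point. We call $\cF$ \emph{purely transcendental} if no covering family of algebraic curves is tangent to $\cF$.

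For smooth $X$, let $J^k_r(X)$ be the variety of $k$-jets of immersions $(\C^r,0)\to X$.

\subsection{Known results}

\begin{fact}[Siu; {\cite[Theorem~2.2.15]{Laz}}]\label{siu}
If $P,Q$ are nef classes in dimension $m$ and $Q^m>0$, then $P\le m\frac{P\cdot Q^{m-1}}{Q^m}Q$.
\end{fact}

\begin{fact}\label{jets}
Let $T$ be smooth, projective and of general type, and let $H$ be a line bundle on $T$. There are $k_0\ge1$, $c>0$ and a proper closed subset $\cN\subset J^{k_0}_1(T)$ with the following property. Let $\nu\colon T'\to T$ be a morphism from a smooth projective variety, with $\nu^*H$ big, which sends some curve jet into $J_1^{k_0}(T)\setminus\cN$. Then $K_{T'}\ge c\,\nu^*H$.
\end{fact}

\begin{proof}
By Demailly \cite[Theorem~0.5]{Dem}, there is a nonzero Green--Griffiths jet differential on $T$ with values in $H^{-1}$, of some order $k_0$ and weight $m\ge1$. Let $\cN$ be its zero set. Its pull-back to $T'$ is nonzero. The standard filtration of the bundle of jet differentials then gives an injection $\nu^*H\to(\Omega^1_{T'})^{\otimes j}$ with $1\le j\le m$.

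By Campana--P\u aun \cite[Theorem~1.3 and Section~7]{CP}, a big line bundle in a tensor power of $\Omega^1_{T'}$ forces $K_{T'}$ to be big, and then every torsion-free quotient of $(\Omega^1_{T'})^{\otimes j}$ has pseudo-effective determinant. Hence $\nu^*H\le jr^{j-1}K_{T'}$, where $r=\dim T'\le\dim T$.
\end{proof}

\begin{fact}\label{jouanolou}
If a primitive map preserves a foliation $\cF$ of rank strictly between $0$ and $n$, then $\cF$ is purely transcendental, and each model has only finitely many $\cF$-invariant prime divisors.
\end{fact}

Indeed, the maximal algebraically integrable subfoliation of $\cF$ is nonzero unless $\cF$ is purely transcendental \cite[Section~2]{LPT}. The field of rational first integrals is nontrivial if there are infinitely many invariant prime divisors; this is Jouanolou's theorem, in the form proved in \cite{BLLM}. Both objects are preserved by the map.

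Let $\mathbf W$ be the Lie algebra of formal vector fields on $(\C^n,0)$, and let $\fm\subset\C[[t_1,\dots,t_n]]$ be the maximal ideal. For a closed subalgebra $\fg\subset\mathbf W$, let $\fg_0$ consist of the fields in $\fg$ vanishing at $0$. We call $\fg$ \emph{transitive} if $\fg/\fg_0=\C^n$.

\begin{fact}[Cartan; see \cite{GQS,Gui}]\label{cartan}
Let $\fg$ be closed, transitive and infinite dimensional, and suppose that $\fg_0$ is a maximal subalgebra. Then $\fg$ is one of the following: $\mathbf W$; the algebra of all fields preserving a formal volume form or a formal symplectic form, either exactly or up to a constant factor; the algebra of all fields preserving a formal contact distribution.
\end{fact}

In the contact case, let $U\subset\C^n$ be the contact hyperplane at $0$. It is the only hyperplane stable under the linear parts of $\fg_0$. In the other cases, conditions involving $U$ are to be ignored.

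\begin{fact}\label{flexible}
Let $\fg$ be as in Fact~\ref{cartan}, with $n\ge2$.
\begin{enumerate}
\item If $y\in\fm$ and $\ker dy(0)$ is a hyperplane different from $U$, then $\fg_0\,y\supset\fm^2$.
\item If $\gamma$ is a formal immersed curve with $\gamma'(0)\notin U$, then every vector field along $\gamma$ vanishing at $0$ is the restriction of an element of $\fg_0$.
\end{enumerate}
\end{fact}

\begin{proof}
Suppose first that $\fg$ contains all divergence-free fields. Choose volume-preserving coordinates in which $y=t_1$, respectively in which $\gamma$ is the $t_1$-axis. Then use the fields
\[
\psi\,\partial_1-\Big(\int_0^{t_2}\partial_1\psi\,dt_2\Big)\partial_2,\qquad\text{respectively}\qquad\sum_i a_i(t_1)\partial_i-a_1'(t_1)t_2\,\partial_2 .
\]
In the symplectic and contact cases, $\fg$ contains the field $\xi_h$ with any Hamiltonian $h$. The map $h\mapsto\xi_hy$ is a first order operator whose principal part is a vector field not vanishing at $0$. So for $\psi\in\fm^2$ the equation $\xi_hy=\psi$ has a solution $h\in\fm^3$. This gives (1).

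In the symplectic case, prescribing $\xi_h$ along $\gamma$ means prescribing $dh$ along $\gamma$. In the contact case it means prescribing $h|_\gamma$ and the restriction of $dh$ to the contact hyperplanes, which are transverse to $\gamma$. Both can be done freely. This gives (2).
\end{proof}

\begin{fact}[Prokhorov--Shramov \cite{PS}, Birkar \cite{Bir}]\label{jordan}
A finite group of birational automorphisms of a rationally connected $n$-fold has a normal abelian subgroup of index bounded in terms of $n$.
\end{fact}

\begin{fact}[Reid \cite{Reid}]\label{reid}
Let $G$ be a finitely generated profinite group and $\phi$ an isomorphism of $G$ onto an open subgroup. Then $G=R\rtimes Q$ for closed subgroups $R,Q$ such that $\phi(Q)=Q$, $\phi(R)\subset R$, $\bigcap_m\phi^m(R)=1$, and $R$ is pronilpotent.
\end{fact}

\begin{fact}[\cite{Am,Poonen}; see {\cite[Section~3]{Xie}}]\label{padic}
Let $h$ be a dominant rational self-map of a variety $Z$ over a finitely generated field $L$ of characteristic $0$, and let $Z^\circ$ be a smooth dense affine open subset. After a finite extension of $L$, there exist:
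\begin{itemize}
\item a dense embedding of $L$ in a finite extension $L_v$ of some $\Q_p$;
\item a polydisc $\mathbb U$, open in $Z^\circ(L_v)$, whose points have well-defined $h$-orbits in $Z^\circ$;
\item an integer $N\ge1$ and an action $(\Theta_t)_{t\in\Z_p}$ on $\mathbb U$, given by convergent power series, with $\Theta_m=h^{Nm}$ for all integers $m\ge0$.
\end{itemize}
\end{fact}

\section{Geometric results}\label{useful}

\subsection{Galois closures of general type}

\begin{prop}\label{generaltype}
If $f$ is primitive and does not have small monodromy, then the Galois closure of some iterate of $f$ is of general type.
\end{prop}

\begin{proof}
Assume that none is of general type. Let $F=K(X)$, and extend $f^*$ to an automorphism $\sigma$ of $\overline F$. Let $\Omega$ be the directed union of the Galois closures of the extensions $\sigma^aF/\sigma^bF$, for integers $a\le0\le b$. Then $\sigma\Omega=\Omega$ and $\Omega/F$ is Galois, say with group $G$. The map $\phi(\tau)=\sigma^{-1}\tau\sigma$ is an isomorphism of $G$ onto a subgroup of index $\deg f$. The group $\IMG(f)$ is the image of $G$ acting on the sets $G/\phi^m(G)$.

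A \emph{level} is a model of a finite Galois extension of $F$ inside $\Omega$. By assumption no level is of general type. If a field $K\subset E\subset\Omega$ is stable under $G$ and $\sigma$, then it is algebraic over the $\sigma$-stable field $E\cap F$. By primitivity,
\begin{equation}\label{dichotomy}
E=K\qquad\text{or}\qquad\operatorname{trdeg}_KE=n.
\end{equation}
We apply this to three fields. Each is stable because it is defined functorially for dominant rational maps between levels.

Let $E_1$ be the union of the function fields of the maximal rationally connected quotients of the levels. If $E_1=K$, all levels are rationally connected, and $G$ is virtually abelian by Fact~\ref{jordan} and compactness. So by \eqref{dichotomy} we may assume that some level $T$ is not uniruled. Then $K_T\ge0$ by \cite{BDPP}.

Let $E_2$ be the set of $h\in\Omega$ for which there are $\epsilon>0$ and a level $T'$, with $h\colon T'\to\mathbb P^1$ a morphism, such that $K_{T'}\ge\epsilon\,h^*\OO(1)$. This inequality persists on higher levels. The classes attached to $h_1+h_2$ and to $h_1h_2$ are at most the sum of those attached to $h_1$ and $h_2$, so $E_2$ is a field. If it had transcendence degree $n$, some level would be of general type. So $E_2=K$. In particular, every level has Kodaira dimension at most $0$.

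Let $E_3$ be the union of the function fields of the Albanese images of the levels. If $E_3\ne K$, all high levels have maximal Albanese dimension and Kodaira dimension $0$. They are then birational to abelian varieties \cite{Kaw}, so $G$ is virtually abelian. We may thus assume $E_3=K$, so that $\operatorname{Pic}(T)$ is finitely generated.

Suppose that infinitely many prime divisors of $T$ ramify in $\Omega$. Then some nonconstant $h\in K(T)$ has its divisor supported on them. Let $D$ be its divisor of zeros, and choose a level $q\colon T'\to T$ ramified over every component of $D$. The ramification divisor of $q$ contains all $q$-exceptional divisors, so it contains every component of $q^*D$. Since $K_T\ge0$, we get $K_{T'}\ge\epsilon q^*D$ for some $\epsilon>0$. Thus $h\in E_2$, a contradiction. Hence $\Omega$ is unramified over a dense open subset of $T$. So $f$ is post-critically finite and $G$ is finitely generated.

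Write $G=R\rtimes Q$ as in Fact~\ref{reid}, and let $R=\prod_pR_p$ be the Sylow decomposition. Then $G/\phi^m(G)=\prod_pR_p/\phi^m(R_p)$. The finitely generated group $Q$ acts on the sets $\phi^m(R_p)/\phi^{m+1}(R_p)$, each of size at most $\deg f$. So an open subgroup $Q_0$ acts trivially on all of them.

Let $Q'\subset Q_0$ be a pro-$\ell$ subgroup with $\ell\ne p$. By coprime action, each of these cosets contains an element fixed by $Q'$. As $\bigcap_m\phi^m(R_p)=1$, the group $Q'$ centralizes $R_p$. Therefore $RQ_0$ acts on each $R_p/\phi^m(R_p)$ through a $p$-group, and $\IMG(f)$ is virtually pronilpotent. In every case $f$ has small monodromy.
\end{proof}

\subsection{Wronskians and branch divisors}

In this subsection $Y$ is a projective variety, $H$ is very ample on $Y$, and $\cF$ is a foliation of rank $r\ge1$, possibly the whole tangent sheaf. Let $s(\cF)$ be the supremum of the ratios $k/D$ such that $H^0(DH)$ generates the $k$-jets along the leaf of $\cF$ at a general point. If $(k,D)$ has this property, so does $(jk,jD)$ for all $j\ge1$. When $\cF$ is the tangent sheaf we write $s(Y)$. Counting sections gives $s(Y)^{\dim Y}\le\deg Y$.

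The next lemma adapts the differentiation argument of \cite{EKL}.

\begin{lemma}\label{seshadri}
If $\cF$ is purely transcendental, then $s(\cF)=\infty$.
\end{lemma}

\begin{proof}
Suppose $s(\cF)<t$ for an integer $t$. Let $L$ be a small piece of a leaf in an affine chart, and let $y\in L$. Let $(\OO,\fm)$ be the localization, at the ideal of the diagonal, of the analytic local ring of $L\times L$ at $(y,y)$. It is regular of dimension $r$. It contains its residue field $M$, the field of meromorphic germs on the first factor. Let $V_D\subset\OO$ be the $M$-span of the polynomials of degree at most $D$ in the coordinates of the second point. Let $\mathfrak a$ be the ideal generated by all $V_D\cap\fm^{tD}$ with $D\ge1$.

Suppose that $\mathfrak a$ is $\fm$-primary. Then for some $D_0$ the space $V_{D_0}\cap\fm^{tD_0}$ generates an $\fm$-primary ideal $\fq$, and $\OO=V_{D_1}+\fq$ for some $D_1$. By induction, $\OO=V_{D_1+jD_0}+\fm^{tjD_0}$ for all $j$. This gives $s(\cF)\ge t$, which is false. So $\mathfrak a$ has a minimal prime $\fp$ of height $c<r$. It defines an irreducible germ $I\subset L\times L$ of codimension $c$ containing the diagonal.

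We claim that
\begin{equation}\label{differentiate}
V_D\cap\fm^{tD+j}\subset\fp^{j+1}\OO_\fp .
\end{equation}
Indeed, derivatives in the first variable preserve $V_D$ and lower the $\fm$-adic order by at most one. So, for an element of the left side, all such derivatives of order at most $j$ vanish on $I$. Since $I$ contains the diagonal, its second projection is submersive at a general point. These derivatives therefore span the normal directions to $I$, and \eqref{differentiate} follows.

Let $z_1,\dots,z_w$ be a maximal set of coordinates of the second point that are algebraically independent over $M$ modulo $\fp$. Choose a system of parameters $u_1,\dots,u_c$ of $\OO_\fp$ lying in some $V_{D_0}$, and now let $\fq\subset\OO_\fp$ be the ideal they generate. They form a regular sequence. So the monomials $u^\alpha z^\beta$ with $|\alpha|,|\beta|<D$ are linearly independent over $M$ modulo $\fq^D$. They lie in $V_{(D_0+1)D}$, and their number grows like $D^{c+w}$.

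If $c+w>r$, then for any fixed $T$ and large $D$, a nontrivial combination of these monomials lies in $\fm^{TD}$. For $T$ large, \eqref{differentiate} puts it in $\fq^D$, a contradiction. Thus $w\le r-c$.

For general $y'\in L$, the fiber $I_{y'}$ has dimension at least $r-c>0$ at $y'$, and it lies in an algebraic set of dimension $w\le r-c$. So it contains a germ of an algebraic curve through $y'$. As $L$ was arbitrary, the algebraic curves tangent to $\cF$ cover a set of positive measure. They form countably many algebraic families, so one family is covering. This contradicts the hypothesis.
\end{proof}

For $\epsilon>0$, let $\cP(\epsilon)$ be the convex set of nef classes $P$ on $Y$ such that
\[
P_{Y'}\le K_{\cF,Y'}+\epsilon H_{Y'}\qquad\text{on every model }Y'.
\]

\begin{lemma}\label{pullback}
If a dominant self-map $g$ of $Y$ preserves $\cF$ and $g^*H\le CH$, then $g^*\cP(\epsilon)\subset\cP(C\epsilon)$.
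\end{lemma}

\begin{proof}
Let $P\in\cP(\epsilon)$ and fix a model $Y_1$. Choose a model $Y_2$ carrying $P$ and $H$ such that $g\colon Y_1\dra Y_2$ contracts no divisor. In codimension one, $dg$ is a generically bijective map of vector bundles $\cF\to g^*\cF$. Hence $(g^*K_{\cF,Y_2})_{Y_1}\le K_{\cF,Y_1}$. Now pull back the inequality $P\le K_{\cF,Y_2}+\epsilon H$.
\end{proof}

For such a map $g$, let $\Delta_{Y'}$ be the sum of the prime divisors of $Y'$ which ramify in the field extension defined by $g$ and are not $\cF$-invariant.

\begin{prop}\label{wronskian}
Fix $n,e,C\ge1$. There is a constant $C_1=C_1(n,e,C)$ with the following property. Suppose that $\dim Y\le n$, that $g$ preserves $\cF$, that $\deg g=e$, and that $g^*H\le CH$. If $s(\cF)>4(n+1)C/\epsilon$, then there is $P\in\cP(\epsilon)$ such that $\Delta_{Y'}\le C_1P_{Y'}$ on every model $Y'$.
\end{prop}

\begin{proof}
\emph{Step 1: the Wronskian class.} Choose $D\ge e$ and an even integer $k=2l$, with $k/D>4(n+1)C/\epsilon$, such that $H^0(DH)$ generates the $k$-jets along $\cF$ at a general point. Let $V$ be the space of sections of $L=Dg^*H+eH$ spanned by $g^*H^0(DH)\cdot H^0(eH)$. The second factor separates the $e$ points of a general fiber of $g$. So by Nakayama's lemma, $V$ generates the $k$-jets along $\cF$ at these $e$ points simultaneously.

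For general $y$ and $j\le k$, let $\Lambda_j(y)\subset V^*$ be spanned by the derivatives of order at most $j$ along the leaf at $y$. Put $N=\dim\Lambda_k(y)=\binom{k+r}{r}$. Let $W$ be the nef class obtained by pulling back the Pl\"ucker class under $y\mapsto\Lambda_k(y)$. On any model, the Pl\"ucker coordinates are sections of the determinant of the bundle of $k$-jets of $L$ along $\cF$. Therefore
\[
W_{Y'}\le NL_{Y'}+\frac{kN}{r+1}K_{\cF,Y'} .
\]
As $L\le2CDH$, the class $P'=\frac{r+1}{kN}W$ belongs to $\cP(\epsilon/2)$.

\emph{Step 2: vanishing along the branch divisor.} Fix a model $Y'$. Let $q\colon T\to Y'$ be a sufficiently high model of the Galois closure of $g$, and let $p_1,\dots,p_e\colon T\dra Y$ be the maps with $gp_i=q$. The spaces $\Lambda_k(p_i(\cdot))$ extend to subbundles of $V^*\otimes\OO_T$, which are generically in direct sum by Step~1. A general coordinate of their exterior product is thus a nonzero section $\omega$ of $\sum_ip_i^*W$.

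Take a general point of a component of $\Delta_{Y'}$. Since this component is not $\cF$-invariant, there are local coordinates $(t,w)$ in which it is $\{t=0\}$ and $\partial_t\in\cF$. Along a divisor $E$ above it, $q$ has the form $(u,w)\mapsto(u^b,w)$ with $b\ge2$. Let $\zeta$ be a primitive $b$-th root of unity. The inertia group acts faithfully on the $p_i$, so $p_{i'}(u,w)=p_i(\zeta u,w)$ for some $i\ne i'$.

Fix a general $w$. The punctured curve $u\mapsto p_i(u,w)$ lies in a leaf. Along it, the spaces $\Lambda_j$ extend across $u=0$ as subbundles of $V^*\otimes\C\{u\}$, and $\partial_u\Lambda_j\subset\Lambda_{j+1}$. If $\lambda$ is a section of $\Lambda_l$, Taylor's formula gives
\[
\lambda(\zeta u)=\sum_{a\le l}\frac{(\zeta-1)^au^a}{a!}\lambda^{(a)}(u)+O(u^{l+1})\ \in\ \Lambda_k+u^{l+1}V^*\otimes\C\{u\}.
\]
So $\binom{l+r}{r}$ vectors in a frame of the $i'$-th subbundle lie in the $i$-th subbundle modulo $u^{l+1}$. Hence
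\[
\operatorname{ord}_E\omega\ge(l+1)\binom{l+r}{r}\ge2^{-r-1}kN .
\]
Pushing forward the divisor of $\omega$, we obtain
\begin{equation}\label{branch}
\Delta_{Y'}\le2^{r+1}\,q_*\sum_ip_i^*P' .
\end{equation}

\emph{Step 3: comparison with a pull-back.} Let $m=\dim Y$ and $v=\sup\{P^m:P\in\cP(\epsilon)\}$. Then $v$ is finite, being at most the volume of $K_{\cF}+\epsilon H$ on a fixed model. It is positive because $P'+\frac\epsilon2H\in\cP(\epsilon)$. Choose $P\in\cP(\epsilon)$ with $P^m\ge v/2$, and put $\theta=1/(2C)$. By Lemma~\ref{pullback}, $(1-\theta)P'+\theta g^*P\in\cP(\epsilon)$. Thus
\[
m(1-\theta)\theta^{m-1}\,P'\cdot(g^*P)^{m-1}\le v\le2(g^*P)^m .
\]
Fact~\ref{siu} gives $P'\le4(2C)^{m-1}g^*P$, and so $p_i^*P'\le4(2C)^{m-1}q^*P$. Since $\deg q\le e!$, inequality \eqref{branch} proves the assertion on every model carrying $P$. The other models follow by push-forward.
\end{proof}

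\subsection{Absence of invariant foliations}

For the rest of Section~\ref{useful}, $X$ is smooth and projective, and $f$ satisfies the hypotheses of Theorem~\ref{geometric}. These hypotheses pass to iterates. Let $q\colon\widetilde X\to X$ be a model of the Galois closure of $f$.

\begin{prop}\label{nofoliations}
No cartesian extension $(Z,f_Z)$, with $Z$ smooth and projective, carries $f_Z$-invariant, purely transcendental foliations $\cF_1,\dots,\cF_l$ of positive rank such that only finitely many prime divisors of $Z$ are invariant under all the $\cF_i$.
\end{prop}

\begin{proof}
Suppose otherwise. Replacing $f$ by an iterate, we have $\pi f_Z=f\pi$. Let $H$ and $H_X$ be very ample on $Z$ and $X$, and choose $C\ge1$ with $f_Z^*H\le CH$. Let $T_m\to Z$ be the finite cover obtained by normalizing $Z$ in a component of the pull-back, along $f_Z^m$, of the Galois closure of $f_Z$. Its degree is bounded independently of $m$. There is a dominant rational map $T_m\dra\widetilde X$ lying over $f^m\pi$.

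We claim that the branch divisor of $T_m\to Z$ has bounded degree. Let $D_i$ be the sum of its components that are not $\cF_i$-invariant. On a sufficiently high model $Z'$, the map $f_Z^m$ sends each of them onto a divisor that ramifies in the extension defined by $f_Z$. This image divisor is not $\cF_i$-invariant, since through its general point passes a germ of curve tangent to $\cF_i$ and not contained in it.

By Lemma~\ref{seshadri}, Proposition~\ref{wronskian} applies to $f_Z$ and $\cF_i$ with $\epsilon=C^{-m}$. Let $P_i$ be the resulting class, and take $Z'$ high enough to carry it. By Lemma~\ref{pullback},
\[
D_i\le C_1\big((f_Z^m)^*P_i\big)_Z\le C_1\,(K_{\cF_i,Z}+H).
\]
The right side does not depend on $m$. The remaining components of the branch divisor belong to a fixed finite set. This proves the claim.

Let $\Gamma\subset Z$ be a general complete intersection curve for $H$, and let $\Gamma_m$ be the normalization of a component of its preimage in $T_m$. By the claim, purity of the branch locus and the Hurwitz formula, the genus $g_m$ of $\Gamma_m$ is bounded. The maps $\Gamma_m\to\widetilde X$ move in a dominating family, so their normal sheaves are generically generated by sections. Hence $K_{\widetilde X}\cdot\Gamma_m\le2g_m-2$.

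Since $K_{\widetilde X}$ is big, it follows that $(f^m\pi)^*H_X\cdot H^{\dim Z-1}$ is bounded. By Fact~\ref{siu}, $(f^m\pi)^*H_X\le C_2H$ for all $m$. This is impossible, because
\[
\big((f^m\pi)^*H_X\big)^n\cdot H^{\dim Z-n}=(\deg f)^m\,(\pi^*H_X)^n\cdot H^{\dim Z-n}\longrightarrow\infty .\qedhere
\]
\end{proof}

\begin{cor}\label{nostructure}
\begin{enumerate}
\item No cover preserves a foliation of rank strictly between $0$ and $n$.
\item On no cartesian extension $Z$ do the $f_Z$-invariant rational vector fields span the general tangent space.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Fact~\ref{jouanolou} and Proposition~\ref{nofoliations}. For (2), suppose that they do span, and consider $f_Z\times\mathrm{id}$ on $Z\times\mathbb A^1\times\mathbb G_m$. Its general tangent space has a basis of invariant fields $\xi+a\partial_t+bu\partial_u$ with $a,b\in\C^*$. Each of them defines a purely transcendental foliation of rank one, since $ue^{-bt/a}$ is constant on its leaves. A divisor invariant under all these foliations lies in the closed set where the fields fail to be a regular frame. This contradicts Proposition~\ref{nofoliations}.
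\end{proof}

In particular, Theorem~\ref{geometric}(1) holds.

\subsection{The Lie algebra of $f$}

Assume $n\ge2$. We construct the Lie algebra of the Malgrange pseudogroup of $f$; compare \cite{Mal,CR}.

Let $\Fr_k=J^k_n(X)$ be the bundle of $k$-frames. The map $f$ acts on it by composition on the left. Each $\xi\in\mathbf W$ acts by infinitesimal reparametrization, which defines a derivation $\hat\xi$ from functions on $\Fr_k$ to functions on $\Fr_{k+1}$. These derivations commute with $f^*$ and respect brackets up to sign. They identify $\mathbf W$ with each tangent space of $\varprojlim\Fr_k$.

Let $\cI_k\subset K(\Fr_k)$ be the field of functions fixed by some iterate of $f$, and let $\cI=\bigcup_k\cI_k$. Each $\cI_k$ is algebraically closed in $K(\Fr_k)$. It is finitely generated, hence fixed by a single iterate. Primitivity gives $\cI_0=K$.

Choose a formal frame $p=(p_k)$ over $\C$ with every $p_k$ generic over $K$, and let $x\in X(\C)$ be its base point. We use $p$ to identify the formal neighborhood of $x$ with $(\C^n,0)$. Let $Z_k\subset\Fr_k$ be the closure of the level set of $\cI_k$ through $p_k$. It is irreducible, smooth at $p_k$, and preserved by an iterate of $f$. Set
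\[
\fg=\{\xi\in\mathbf W:(\hat\xi h)(p)=0\text{ for all }h\in\cI\}.
\]

\begin{lemma}\label{malgrange}
The space $\fg$ is one of the Lie algebras of Fact~\ref{cartan}. In the contact case there is an $f$-invariant rational contact distribution $\cD$ on $X$, defined over $K$, with $\cD_x=U$. It is the same for all iterates of $f$.
\end{lemma}

\begin{proof}
For $h\in\cI$, the function $\hat\xi h$ is a $\C$-linear combination of elements of $\cI$, so it is constant on $\varprojlim Z_k$. Hence $\fg$ is a closed subalgebra, and $\hat\xi$ is tangent to $\varprojlim Z_k$ for all $\xi\in\fg$.

The fields $\cI_{k+1}$ and $K(\Fr_k)$ are linearly disjoint over $\cI_k$. To see this, take a shortest relation over $K(\Fr_k)$ among elements of $\cI_{k+1}$, with one coefficient equal to $1$, apply an iterate of $f^*$, and subtract. So $Z_{k+1}\to Z_k$ is smooth at $p_{k+1}$, and $\fg$ surjects onto each $T_{p_k}Z_k$. As $Z_0=X$, the algebra $\fg$ is transitive. Each $Z_k$ is a cartesian extension, because $f$ induces isomorphisms between general fibers of $\Fr_k$.

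If $\fg$ were finite dimensional, then $Z_{k+1}\to Z_k$ would be generically finite for large $k$. The derivations $\hat\xi$, $\xi\in\fg$, would extend uniquely to invariant rational vector fields on $Z_{k+1}$, spanning its general tangent space. Corollary~\ref{nostructure}(2) excludes this.

Let $U'\subset\C^n$ be stable under the linear parts of $\fg_0$. Consider the map from $Z_1$ to the Grassmann bundle of $TX$ that sends a frame to the image of $U'$ under that frame. The general vertical tangent spaces of $Z_1\to X$ are spanned by $\fg_0$, so the differential of this map kills them. Its image $X'$ is therefore a cover of $X$, and it carries a tautological invariant distribution.

Let $\alpha$ be a $1$-form on $X'$ annihilating this distribution, pulled back to $\varprojlim Z_k$. If $\xi,\eta\in\fg$ have their values at $0$ in $U'$, then $\alpha(\hat\xi)=\alpha(\hat\eta)=0$, and so
\begin{equation}\label{levi}
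d\alpha(\hat\xi,\hat\eta)=\pm\,\alpha\big(\widehat{[\xi,\eta]}\big).
\end{equation}
If $\fg_0\subsetneq\mathfrak h\subsetneq\fg$ were a subalgebra, then by \eqref{levi} the distribution attached to $U'=\mathfrak h/\fg_0$ would be integrable. Corollary~\ref{nostructure}(1) excludes this. So Fact~\ref{cartan} applies.

Finally, suppose that we are in the contact case. At a general $1$-frame, the vertical vectors killed by $d\cI_1$ form a subspace of $\mathfrak{gl}_n$ with a unique stable hyperplane, because this holds at $p_1$. By uniqueness, the image of this hyperplane in $TX$ depends only on the base point of the frame. This defines an $f$-invariant distribution $\cD$ over $K$, which depends only on $\cI_1$. It is a contact distribution by \eqref{levi}.
\end{proof}

Outside the contact case, conditions involving $\cD$ are to be ignored.

\subsection{Jets of invariant subvarieties}

Fix a very ample $H$ on $X$. Let $\mathcal Y$ be a collection of irreducible $r$-dimensional subvarieties over $K$ with dense union, where $0<r<n$. Let $\Sigma^k\subset J^k_r(X)$ be the closure of the set of jets that parametrize a member of $\mathcal Y$ at a smooth point. We call $\mathcal Y$ \emph{stable} if, for every $k$, the map $f$ sends each component of $\Sigma^k$ that dominates $X$ into $\Sigma^k$.

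\begin{prop}\label{genericjets}
Let $\mathcal Y$ be stable and let $A>0$. Then some $Y\in\mathcal Y$ has $s(Y)>A$. Suppose moreover that no member of $\mathcal Y$ is tangent to $\cD$, and let $\cN\subset J^{k_0}_1(X)$ be a proper closed subset over $K$. Then $Y$ can be chosen so that its smooth locus also contains a curve jet outside $\cN$.
\end{prop}

\begin{proof}
We first find $k\ge k_0$ and $D$ with $k/D>A$, and a $k$-jet $\varphi(x_1,\dots,x_r)$ vanishing at $0$, such that
\begin{equation}\label{good}
\text{the polynomials of degree $\le D$ in $x_1,\dots,x_r,\varphi$ span all $k$-jets at $0$.}
\end{equation}
Take an integer $a>A$, and put $x_i=t_i^a$ and $\varphi=\sum t_i$. These functions generate the field $\C(t_1,\dots,t_r)$. So there are $D_0$ and a nonzero $\delta\in\C[x_1,\dots,x_r]$ such that, for all $j$, the polynomials of degree at most $j+D_0$ in $x_i,\varphi$ contain $\delta\cdot\C[t]_{\le aj}$. Now take $j$ large and move a general point to the origin. Condition \eqref{good} is open in $\varphi$, and it is unaffected by adding a linear form to $\varphi$.

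Among the components of $\Sigma^k$ that dominate $X$, those of largest dimension are mapped to one another by $f$. So one of them, say $\Sigma$, is preserved by an iterate. To a general $k$-frame, attach the fiber of $\Sigma$ over its base point, read in that frame as a subvariety of the space of jets at $0\in\C^n$. This assignment is invariant under an iterate, so its Chow coordinates lie in $\cI_k$. It is therefore constant on $Z_k$.

Consequently $\Sigma_x$ is preserved by every $k$-jet of diffeomorphism $\tau$ near the identity with $p_k\tau\in Z_k$. These $\tau$ form a smooth germ $\mathcal G$, whose tangent space is the image of $\fg_0$.

The variety $\Sigma$ is the closure of a union of jet varieties of members of $\mathcal Y$, and a contact distribution has no integral hypersurface. So we can choose $\iota\in\Sigma_x$ whose tangent space $T$ is different from $U$. Under the additional hypothesis we can also arrange $T\not\subset U$.

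Choose affine-linear coordinates $x_1,\dots,x_{r+1}$ for the embedding given by $H$, vanishing at $x$. We require that $x_1,\dots,x_r$ be coordinates along $\iota$, and that $\ker dx_{r+1}$ be a hyperplane of $T_xX$ which contains $T$ and differs from $U$. Along $\tau\iota$ we have $x_{r+1}=\varphi_\tau(x_1,\dots,x_r)$ for a unique jet $\varphi_\tau$. Put $y=x_{r+1}-\varphi_{\mathrm{id}}(x_1,\dots,x_r)$. The derivative of $\tau\mapsto\varphi_\tau$ in the direction $\xi\in\fg_0$ is the restriction of $\xi y$ to $\iota$.

By Fact~\ref{flexible}(1), this map is a submersion to the space of jets modulo linear forms. Hence $\mathcal G\iota$ meets the open set $\mathcal U_1\subset J^k_r(X)$ of jets along which $H^0(DH)$ generates all $k$-jets.

Under the additional hypothesis, choose a line $\ell\subset\C^r$ over $\Q$ on which $\iota$ is transverse to $U$. By Fact~\ref{flexible}(2), the map $\tau\mapsto\tau\iota|_\ell$ is a submersion to the space of curve jets at $x$. The fiber $\cN_x$ is a proper subset of that space, since $x$ is generic over $K$. So $\mathcal G\iota$ meets the open set $\mathcal U_2$ of jets whose restriction to $\ell$ lies outside $\cN$. Without the additional hypothesis, put $\mathcal U_2=J^k_r(X)$.

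As $\mathcal G$ is irreducible, $\Sigma$ meets $\mathcal U_1\cap\mathcal U_2$. Hence so do the jets of some $Y\in\mathcal Y$.
\end{proof}

\begin{cor}\label{nofamilies}
Let $f_T$ be a dominant self-map of a variety $T$ over $K$. Let $W\subset T\times X$ be an irreducible subvariety over $K$ that dominates both factors and on which $f_T\times f$ induces a dominant self-map. Then $W=T\times X$, or $W\to T$ is generically finite.
\end{cor}

\begin{proof}
This is trivial if $n=1$. If it fails, let $\mathcal Y$ consist of the components of the fibers of $W$ over the $K$-points of a small dense open subset of $T$. Then $\Sigma^k$ is the closure of the image of the irreducible variety of relative jets of $W/T$, on which $f_T\times f$ acts dominantly. So $\mathcal Y$ is stable. Its members have bounded degree, hence bounded $s(Y)$. This contradicts Proposition~\ref{genericjets}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geometric}(2)]
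Suppose that the totally invariant subvarieties of some dimension $r<n$ which are not tangent to $\cD$ are dense. Then $r>0$, and they form a stable collection.

Write $f$ using forms of degree $C$ for $H$. Let $V_0\subset V$ be a dense open set on which these forms have no common zero and over which $q\colon\widetilde X\to X$ is finite and \'etale. Apply Fact~\ref{jets} to $\widetilde X$ and $q^*H$, obtaining $k_0$, $c$ and a closed set of jets on $\widetilde X$. Let $\cN\subset J^{k_0}_1(X)$ be a proper closed set containing the image of that set, and also all jets based outside $V_0$.

Let $C_1=C_1(n,\deg f,C)$ and $\epsilon=c/(2C_1)$. Proposition~\ref{genericjets} gives a totally invariant $Y$ with $s(Y)>4(n+1)C/\epsilon$, whose smooth locus has a curve jet outside $\cN$. Since $Y$ meets $V_0$, we have $(f|_Y)^*H\le CH$.

Let $Y'\to Y$ be a resolution, and let $q'\colon\widetilde Y\to Y'$ be a model of a component of $q^{-1}(Y\cap V_0)$. By total invariance, $\widetilde Y$ is the Galois closure of $f|_Y$. A general curve jet of $Y$ lifts to $\widetilde Y$, so Fact~\ref{jets} gives $K_{\widetilde Y}\ge c\,q'^*H$. The ramification formula gives
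\[
q'_*K_{\widetilde Y}\le(\deg q')(K_{Y'}+\Delta_{Y'}),
\]
where $\Delta_{Y'}$ is the reduced branch divisor of $f|_Y$. Applying Proposition~\ref{wronskian} to the tangent sheaf of $Y$, we find
\[
cH\le K_{Y'}+\Delta_{Y'}\le(1+C_1)K_{Y'}+\tfrac c2H .
\]
So $Y$ is of general type. The volume of its canonical class is then positive, and it is at least $\deg(f|_Y)$ times itself. This contradicts $\deg(f|_Y)=\deg f>1$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

To produce dense orbits, we may assume that $K$ is the algebraic closure of a finitely generated field.

\begin{proof}[Proof of Theorem~\ref{geometric}(3)]
Let $h=f\times\dots\times f$ on $Z=X^l$. We show that $h$ has a dense orbit inside any prescribed dense open set $Z^\circ$. We shrink $Z^\circ$ so that it is smooth and affine. In the contact case, let $\alpha_i$ be the pull-back, under the $i$-th projection, of a rational $1$-form defining $\cD$. We may assume that this form is regular and contact on each projection of $Z^\circ$. Let $L$ be a finitely generated field of definition for all the data, and take $L_v,\mathbb U,N,\Theta$ from Fact~\ref{padic}. Let $\theta=\partial_t\Theta_t|_{t=0}$.

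In the contact case, we claim that $\alpha_i(\theta)$ vanishes on no nonempty open subset of $\mathbb U$. We have $\Theta_t^*\alpha_i\wedge\alpha_i=0$ for all integers $t\ge0$, hence for all $t\in\Z_p$. Where $\alpha_i(\theta)$ vanishes identically, differentiation gives $d\alpha_i(\theta,\cdot)\wedge\alpha_i=0$. As $\cD$ is contact, the $i$-th component of $\theta$ vanishes there. An iterate of $f$ is then the identity on a $p$-adic open set. This contradicts $\deg f>1$.

Let $\Xi\subsetneq X$ be a closed set containing all proper subvarieties that are totally invariant under $f^N$ and not tangent to $\cD$; it exists by part (2). Let $h^N\colon V'\to V$ be finite and \'etale, where $V$ and $V'$ are products of dense open subsets of $X$. There is a nonempty open set of points $b\in\mathbb U\cap V\cap V'$ such that no coordinate of $b$ lies in $\Xi$, and $\alpha_i(\theta)(b)\ne0$ for all $i$.

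Choose a dominant, generically finite map $\rho\colon Z\dra\mathbb A^{\dim Z}$ over $L$. Hilbert subsets of $L^{\dim Z}$ are $v$-adically dense \cite{FJ}. Applying this to $\rho h^N$, we can choose $b$ as above, algebraic over $L$, so that the points of $h^{-N}(b)$ are all conjugate over $L(b)$. We view $b$ as a $K$-point.

Let $Y$ be the Zariski closure of the $h^N$-orbit of $b$. It is defined over $L(b)$. A nonzero convergent power series has finitely many zeros in $\Z_p$. So the ideal of any infinite part of the orbit is the prime ideal of functions vanishing identically on $t\mapsto\Theta_t(b)$. Thus $Y$ is geometrically irreducible, $h^N|_Y$ is dominant, and $\theta(b)\in T_bY$.

Some point $h^{Nm}(b)$ is smooth on $Y$. The map $h^{Nm}$ is \'etale at $b$, so it embeds the germ $(Y,b)$ in a smooth germ of the same dimension. Hence $Y$ is smooth at $b$.

We claim that $Y$ is totally invariant under $h^N$. The scheme $h^{-N}(Y\cap V)$ is smooth at all points above $b$, and each of its components contains such a point. One component is $Y\cap V'$. Being defined over $L(b)$, it contains all the points above $b$. So it is the only component, which proves the claim.

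The fibers of $h^N$ are products, so the closure of the projection of $Y$ to any set of factors is also totally invariant. The projection to a single factor is neither contained in $\Xi$ nor tangent to $\cD$, so it is dense in $X$.

Let $Y_j$ be the closure of the projection to the first $j$ factors, and suppose that $Y_{j-1}=X^{j-1}$. The induced self-maps of $Y_j$ and $Y_{j-1}$ have the different degrees $(\deg f)^{Nj}$ and $(\deg f)^{N(j-1)}$. So $Y_j\to Y_{j-1}$ is not generically finite, and Corollary~\ref{nofamilies} gives $Y_j=X^j$. By induction, $Y=X^l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Among all covers $(X',f')$ of $(X,f)$ and all dominant equivariant maps $\pi\colon(X',f')\dra(B,g)$ with $\dim B>0$, choose one with $\dim B$ minimal. Then $g$ is simple. Indeed, if $B'$ is a cover of $B$, then a periodic dominating component of $X'\times_BB'$ is a cover of $X$ that maps onto $B'$.

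The map $f'$ induces bijections between general fibers of $X'\dra X$. So it acts on the variety of orderings of these fibers, commuting with the symmetric group. Passing to a component of that variety and to an iterate, we may assume that $X'\dra X$ is Galois, with a group $\Gamma$ that commutes with $f'$.

The maps $\pi_\gamma=\pi\circ\gamma$, for $\gamma\in\Gamma$, are all equivariant. The field $E$ generated by the fields $E_\gamma=\pi_\gamma^*K(B)$ is stable under $\Gamma$ and $f'^*$. So $E^\Gamma\subset K(X)$ is stable under an iterate of $f$. By primitivity, $F'=K(X')$ is finite over $E$.

We check that $g$ does not have small monodromy. Extend $f'^*$ to an automorphism $\sigma$ of $\overline{F'}$. For a $\sigma$-stable field $M$, put $M^\infty=\bigcup_m\sigma^{-m}M$. The self-map defined by $\sigma$ on $M$ has small monodromy exactly when $M^\infty$ lies in a Galois extension of a finite extension of $M$ that is of one of two kinds: abelian, or pronilpotent and unramified over a dense open set. Each kind is preserved by base change and by finite composita.

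Now $E^\infty$ is the compositum of the $E_\gamma^\infty$, and $[F'^\infty:E^\infty]\le[F':E]$, and $K(X)^\infty\subset F'^\infty$. So if $g$ had small monodromy, then $f$ would too.

In particular $\deg g>1$. By Proposition~\ref{generaltype}, after passing to an iterate, $g$ satisfies the hypotheses of Theorem~\ref{geometric}. Choose a maximal family $\gamma_1,\dots,\gamma_l$ for which
\[
\Pi=(\pi_{\gamma_1},\dots,\pi_{\gamma_l})\colon X'\dra B^l
\]
is dominant. For each $\gamma$, apply Corollary~\ref{nofamilies} to the closure of the image of $(\Pi,\pi_\gamma)$. It shows that $E_\gamma$ is algebraic over $\Pi^*K(B^l)$. So $\Pi$ is generically finite.

There is therefore a dense open subset of $B^l$ such that any orbit contained in it lifts to a well-defined orbit in $X'$, whose image in $X$ lies in a well-defined $f$-orbit. By the preceding proof, this open set contains a dense orbit of a $K$-point. Its lift is dense in $X'$, because $X'$ is irreducible of the same dimension as $B^l$. The image of the lift is then dense in $X$.
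\end{proof}

\begin{proof}[Proof of Corollary~\ref{symmetric}]
Suppose that $f$ has small monodromy. Then $G=\IMG(f)$ has an open normal pronilpotent subgroup $N$. Let $G_0\supset G_1\supset\cdots$ be the stabilizers of the points of a backward orbit of the generic point. The indices $[G:NG_j]$ are nondecreasing and bounded, so they are eventually constant. For large $j$ and all $m$, the group $N\cap G_j$ is therefore transitive on $G_j/G_{j+m}$. The group $G_j$ acts on this set through $\Mon(f^m)$. So every $\Mon(f^m)$ has a transitive nilpotent normal subgroup, contrary to the hypothesis.

Thus Theorem~\ref{main} applies. If $K=\overline\Q$, the dense orbit is defined over a single number field.
\end{proof}

\begin{remark}
A recent preprint of Jiang and Li \cite{JL}, which we have not used above, proves that special smooth quasi-projective varieties have virtually nilpotent fundamental group. Granting it, Theorem~\ref{main} holds for every primitive map whose iterated monodromy group is not \emph{virtually nilpotent}.

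Indeed, consider the last case in the proof of Proposition~\ref{generaltype}. Let $(T_1,\partial)$ be a log smooth compactification of the complement in $T$ of the finitely many ramified divisors. By \cite[Theorem~1.3]{CP}, a Bogomolov sheaf on $(T_1,\partial)$ would be at most a multiple of $K_{T_1}+\partial$. It would then be at most a multiple of the canonical class of a higher level, contradicting $E_2=K$. So this complement is special, and $G$ is virtually nilpotent. Virtual nilpotence passes from $g$ to $f$ as in the proof of Theorem~\ref{main}.
\end{remark}

\begin{remark}
The non-invertible primitive maps that we miss include the finite quotients of regular self-maps of semiabelian varieties, for which Conjecture~\ref{ZDO} follows from \cite{GSa}. We do not know whether there are others. For birational maps, total invariance is the same as invariance and there is no branch divisor, so both halves of our argument become empty. That case appears to need a different method.
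\end{remark}

\end{document}
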